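# Boundary regularity of stationary integral varifolds along a $C^{1,\alpha}$-submanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be an integral $m$-varifold in $\mathbb R^{m+n}$ that is stationary away from an $(m-1)$-dimensional submanifold $\Gamma$ of class $C^{1,\alpha}$. We prove that, near every point of an open dense subset of $\Gamma$, $V$ is a finite sum of classical minimal submanifolds with boundary $\Gamma$. No assumption is made on codimension, density or minimality. For area minimizing currents, this answers Almgren's question on the existence of regular boundary points for $C^{1,\alpha}$ boundaries; the known answer requires $C^{3,\alpha}$.

## 1. Introduction

Let $m\ge2$, $n\ge1$, $\alpha\in(0,1)$, let $U\subset\mathbb R^{m+n}$ be open, and let $\Gamma\subset U$ be a relatively closed $(m-1)$-dimensional $C^{1,\alpha}$-submanifold without boundary. The main result needs two definitions.

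**Definition.** An integral $m$-varifold $V$ in $U$ is *stationary away from $\Gamma$* if $\delta V(Y)=0$ for every $Y\in C^1_c(U\setminus\Gamma;\mathbb R^{m+n})$.

**Definition.** A point $p\in\Gamma$ is a *boundary regular point* of $V$ if $V=\sum_{j=1}^JQ_j|M_j|$ in a neighborhood $O$ of $p$, where $J\ge0$, the $Q_j$ are positive integers, and:

- each $M_j$ is a $C^1$-submanifold with boundary $\Gamma\cap O$, smooth and minimal away from $\Gamma$;
- the $M_j$ are disjoint away from $\Gamma$ and have distinct conormals at each point of $\Gamma\cap O$.

The set of these points is denoted by $\operatorname{Reg_b}(V)$.

**Theorem 1.1.** *If $V$ is an integral $m$-varifold that is stationary away from $\Gamma$, then $\operatorname{Reg_b}(V)$ is open and dense in $\Gamma$.*

The theorem applies to area minimizing currents that take the boundary $\Gamma$ with any multiplicity. For multiplicity one it has the following global consequence.

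**Theorem 1.2.** *Let $\Gamma\subset\mathbb R^{m+n}$ be compact, connected, oriented and of class $C^{1,\alpha}$. Let $T$ be an integral current of least mass with $\partial T=[\![\Gamma]\!]$. Near every point of an open dense subset of $\Gamma$, $T$ is a single submanifold with boundary $\Gamma$. Moreover, the interior regular set of $T$ is connected and has multiplicity one.*

**Remark 1.3.** For general stationary varifolds, Theorem 1.1 relies on one result of a recent preprint: the signed excess theorem of [OA1], stated below as Theorem 4.2. For area minimizing currents, Almgren's approximation theorem replaces it (Remark 4.3). That case, and Theorem 1.2, are therefore independent of [OA1].

The conclusion of Theorem 1.1 is optimal. Let $K\subset\mathbb R^{m-1}$ be closed and nowhere dense, let $V$ be an $m$-plane, and let $\Gamma$ be a smooth graph over $\mathbb R^{m-1}$ that meets the plane exactly in $K$. Then $\operatorname{Reg_b}(V)=\Gamma\setminus K$. Even for minimizers with smooth boundary, the boundary singular set can have the same dimension as $\Gamma$ [DDHM].

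Allard proved that the interior regular set of a stationary integral varifold is dense in its support [Al1]. His boundary theorem [Al2], extended to $C^{1,\alpha}$ boundaries by Bourni [Bo], concerns points of density $\frac12$ and gives no such conclusion. For minimizing hypersurfaces with $C^{1,\alpha}$ boundary, Hardt and Simon proved full boundary regularity [HS].

In higher codimension, Almgren asked whether a minimizer with connected boundary must have a point of density $\frac12$ [Alm, §5.23]. De Lellis, De Philippis, Hirsch and Massaccesi answered this by proving that regular points are dense when $\Gamma$ is $C^{3,\alpha}$ [DDHM]. Their theorem was extended to higher boundary multiplicity in [NR2] for $m=2$, and in [Fl, FR] for all $m$. These results use both minimality and $C^{3,\alpha}$ regularity, and Theorem 1.1 removes both hypotheses. They also allow a curved ambient space, which we do not consider. The recent bounds for the singular set of stationary varifolds [OA1, OA2] concern the interior only.

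### General framework

We keep the outline of [DDHM]. A category argument reduces the problem to *collapsed* points, near which all sheets of $V$ are tangent to one another along $\Gamma$. One then proves decay toward the tangent half-planes. Finally, a unique continuation argument shows that the sheets coincide.

The sheets cannot be labelled, so the last step measures their distance from an average, Almgren's *center manifold* [Alm, DS2]. In [DDHM] this manifold is built from boundary value problems with data $\Gamma$. It must be better than $C^3$ up to the boundary, and so must $\Gamma$.

Nardulli and Resende [NR1] met a similar obstruction in the interior, where a center manifold confined to a rough ambient submanifold is no smoother than that submanifold. Their idea is to drop the constraint. They glue unconstrained local approximations into an *external center manifold*, whose smoothness comes from the elliptic system alone. We apply this idea to the boundary constraint. Our center manifold is glued from interior solutions of the minimal surface system, and no boundary condition is imposed on it.

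### What is new in this work

Without minimality, sheets may be joined by small necks, and no decay theorem at open books is available. In Section 2 we separate the pages of an open book by a barrier argument. In Section 3 we obtain decay at collapsed points from integrality and the monotonicity formula.

The curvature of our center manifold may blow up like $\operatorname{dist}(\cdot,\Gamma)^{\beta-1}$. In Section 6 we therefore replace the frequency function by a Carleman estimate, with a weight whose convexity blows up at the same rate. This estimate needs only a one-sided comparison between mass and tilt.

## 2. Preliminaries and reduction to collapsed points

We refer to [Si1] for varifolds. Points are written $X=(x,y)=(x',x_m,y)=(x',z)$, with $x\in\mathbb R^m$ and $z\in\mathbb R^{n+1}$. Balls in $\mathbb R^{m+n}$ and $\mathbb R^m$ are $\mathbf B_r$ and $B_r$, and $\mathbf C_r=B_r\times\mathbb R^n$. We write $\mu=\|V\|$, $S$ for the projection onto the tangent plane of $V$, and $v^\perp=v-Sv$. For $q\in\Gamma$ let $L_q=q+T_q\Gamma$.

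**Assumption 2.1.** $\mathbf B_{10}\subset U$, and in this ball $\Gamma=\{z=\gamma(x')\}$, where $\gamma(0)=0$, $D\gamma(0)=0$, and $[D\gamma]_\alpha\le\varepsilon$ is small.

This holds after rescaling about any point of $\Gamma$. Constants may depend on $m,n,\alpha$ and an upper bound for $\mu(\mathbf B_{10})$.

We use the standard maximum principle. If $D^2F(X)$ has positive trace on every $m$-plane and $X\notin\Gamma$, then $F|_{\operatorname{spt}V}$ has no local maximum at $X$.

Gluing the functions $\operatorname{dist}(\cdot,L_q)$ with a Whitney partition of unity gives a regularized distance $\rho$, smooth off $\Gamma$. If $q\in\Gamma$ is nearest to $X$, then
$$\big|D^k\big(\rho-\operatorname{dist}(\cdot,L_q)\big)(X)\big|\le C_k\varepsilon|X-q|^{1+\alpha-k}.\tag{2.1}$$

### 2.1. Monotonicity and open books

Let $\phi(t)=\exp(-1/(1-t^2))$ for $|t|<1$ and $\phi=0$ otherwise. Set
$$\Theta(q,r)=c_\phi r^{-m}\int\phi(|X-q|/r)\,d\mu,$$
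normalized to equal $1$ for a plane through $q$. The following lemma is essentially in [Al2, Bo].

**Lemma 2.2.** *Let $q\in\Gamma\cap\mathbf B_3$ and $r\le1$. Then $\mu(\mathbf B_r(q))\le Cr^m$. If $Y\in C^1_c(\mathbf B_r(q))$ and $Y^\nu$ is its component normal to $\Gamma$, then*
$$|\delta V(Y)|\le Cr^{m-1}\sup_\Gamma|Y^\nu|.\tag{2.2}$$
*The function $\hat\Theta(q,r)=\Theta(q,r)+C\varepsilon r^\alpha$ is nondecreasing in $r$, and for $r\le\frac14$,*
$$r^{-m-2}\int_{\mathbf B_r(q)}|(X-q)^\perp|^2d\mu+\varepsilon r^\alpha\le C\big(\hat\Theta(q,4r)-\hat\Theta(q,2r)\big).\tag{2.3}$$

*Proof.* By (2.1), $\operatorname{div}_S\nabla\rho\ge|(\nabla\rho)^\perp|^2/\rho-C\varepsilon\rho^{\alpha-1}$. Hence $\tilde\rho=\rho+\rho^{1+\alpha}$ satisfies $\operatorname{div}_S\nabla\tilde\rho\ge|(\nabla\rho)^\perp|^2/(2\rho)$.

Let $\chi_\delta$ increase from $0$ to $1$ on $[\delta,2\delta]$, with $\chi_\delta'\le2/\delta$. Testing stationarity with a cutoff times $\chi_\delta(\rho)\nabla\tilde\rho$ gives
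$$\int_{\mathbf B_r(q)}\Big(\chi_\delta'|S\nabla\rho|^2+\chi_\delta\frac{|(\nabla\rho)^\perp|^2}{\rho}\Big)d\mu\le\frac Cr\,\mu(\mathbf B_{2r}(q)).$$
As $\delta\to0$, it follows that $\int_{\mathbf B_r(q)}\chi_\delta'|(\nabla\rho)^\perp|^2\to0$ and $\limsup\int_{\mathbf B_r(q)}\chi_\delta'\le Cr^{-1}\mu(\mathbf B_{2r}(q))$. Since $\mu(\Gamma)=0$,
$$|\delta V(Y)|=\lim_{\delta\to0}\Big|\int\chi_\delta'\,Y\cdot S\nabla\rho\,d\mu\Big|\le\frac Cr\,\mu(\mathbf B_{2r}(q))\sup_\Gamma|Y^\nu|.$$

For $Y=\phi(|X-q|/r)(X-q)$ we have $|Y^\nu|\le C\varepsilon r^{1+\alpha}$. Thus
$$r\partial_r\Theta(q,r)\ge c\,r^{-m-2}\int_{\mathbf B_{r/2}(q)}|(X-q)^\perp|^2d\mu-C\varepsilon r^{\alpha-m}\mu(\mathbf B_{2r}(q)).$$
Integrating, we find that $\Theta^*=\sup_{[r_0,1]}\Theta(q,\cdot)$ satisfies $\Theta^*\le C+C\varepsilon\Theta^*$ for every $r_0>0$. This gives the mass bound, and (2.2) and (2.3) follow. ∎

The density $\Theta(q)=\lim_{r\to0}\Theta(q,r)$ is therefore upper semicontinuous on $\Gamma$. By Baire's theorem, its points of continuity are dense. An *open book* with spine $L$ is a finite sum of half-planes bounded by $L$, its *pages*, with positive integer multiplicities.

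**Lemma 2.3.** *Let $\Theta|_\Gamma$ be continuous at $p$, and let $\Gamma\ni q_k\to p$ and $r_k\to0$. A subsequence of the rescalings of $V$ with center $q_k$ and radius $r_k$ converges to an open book with spine $T_p\Gamma$ and total multiplicity $2\Theta(p)$. If $\Theta(p)=0$, then $p\notin\operatorname{spt}V$.*

*Proof.* We have $\Theta(q)\le\hat\Theta(q,r)\le\hat\Theta(q,r_0)$ for $r\le r_0$, so $\hat\Theta(q,r)\to\Theta(p)$ as $(q,r)\to(p,0)$. Take $L=T_p\Gamma=\{z=0\}$. Any limit is integral and stationary off $L$, and has no mass on $L$.

By (2.3), the limit satisfies $(X-q)^\perp=0$ a.e. for each $q\in L$. Its tangent plane is therefore $L\oplus\mathbb Rz$. Testing with multiples of $z/|z|$ and of vectors in $L$ shows that its weight is $dx'\,d|z|$ times a measure on the sphere $\mathbb S^n$. Densities are at least one on the support, so this measure is a finite sum of atoms. They have integer masses.

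For the last assertion, suppose that $X_k\in\operatorname{spt}V\setminus\Gamma$ converge to $p$. Take $q_k\in\Gamma$ nearest to $X_k$ and $r_k=|X_k-q_k|$. The limit is nonzero by interior monotonicity. ∎

### 2.2. Separating the pages

**Lemma 2.4 (Barrier).** *Let $\pi^+=\{y=0,\ x_m\ge0\}$, let $s\ge0$, and let $\delta>0$ be small. Let $Z\subset\operatorname{spt}V\cap\overline{\mathbf B}_1$ be compact. Suppose that each $X\in Z$ satisfies one of the following:*

- *(a) $X\notin\Gamma$ and $Z$ is a neighborhood of $X$ in $\operatorname{spt}V$;*
- *(b) $|X|=1$ and $\operatorname{dist}(X,\pi^+)\le\delta$;*
- *(c) $|z|\le s+\delta|X|^{1+\alpha}$.*

*Then $\operatorname{dist}(X,\pi^+)\le2s+C\delta|X|$ on $Z$.*

*Proof.* With $K=(m+1)/\alpha$, set
$$F=\operatorname{dist}(X,\pi^+)+4\delta\big(K|z|^{1+\alpha}-Kx_m-|X|^{1+\alpha}\big).$$
The first term is convex. Where $z\ne0$, the Hessian of the bracket has trace at least $(1+\alpha)(K\alpha-m)|z|^{\alpha-1}>0$ on every $m$-plane. Hence $F|_Z$ attains its maximum at a point satisfying (b) or (c).

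Assume $8K\delta\le1$. In case (b), $|z|\le x_m+2\delta$, so $F\le0$. In case (c), $F\le2|z|-4\delta|X|^{1+\alpha}\le2s$. ∎

**Proposition 2.5 (Splitting).** *Let $\Theta|_\Gamma$ be continuous at $0$, and let a tangent cone at $0$ have pages with distinct conormals $\omega_1,\dots,\omega_J\in\mathbb S^n$. Put $\zeta(X)=z-\gamma(x')$. For every $\sigma>0$, each $X\in\operatorname{spt}V\setminus\Gamma$ close enough to $0$ satisfies $\big|\zeta/|\zeta|-\omega_j\big|<\sigma$ for some $j$.*

*Proof.* We may assume $4\sigma<|\omega_i-\omega_j|$ for $i\ne j$. Fix $\delta\ll\sigma$. By Lemma 2.3 we can rescale so that $\varepsilon\le\delta$ and:

1. the conclusion holds, with $\delta$ in place of $\sigma$, at the points of $\operatorname{spt}V\cap\overline{\mathbf B}_4$ where $|\zeta|\ge\delta^2$;
2. for $q\in\Gamma\cap\mathbf B_3$ and $r\le1$, the support of $V$ is within Hausdorff distance $\delta^2r$ in $\mathbf B_r(q)$ of an open book with spine $q+T_0\Gamma$.

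Call $X\in\operatorname{spt}V\cap\overline{\mathbf B}_4\setminus\Gamma$ *bad* if the conclusion fails at $X$ and $|\zeta|\ge\frac\delta2(|x'|-1)_+^2$. Suppose bad points exist. Let $X_0$ be one with the largest value $s$ of $|\zeta|$. By (1), $s<\delta^2$ and $|x_0'|\le2$. Put $q=(x_0',\gamma(x_0'))$ and
$$Z=\{X\in\operatorname{spt}V\cap\overline{\mathbf B}_1(q):\ |\zeta|\ge2s+\delta|X-q|^2\}.$$

Since $\frac\delta2(|x'|-1)_+^2\le2s+\delta|X-q|^2$, the set $Z$ contains no bad point. It is thus a disjoint union of compact sets $Z_j$, one for each $\omega_j$. Let $\pi_j^+$ be a half-plane bounded by $L_q$ whose conormal is within $C\varepsilon$ of $\omega_j$. Lemma 2.4, centered at $q$, applies to $Z_j$ and $\pi^+_j$ with parameters $2s$ and $C\delta$; condition (b) comes from (1).

Take $r=s/\delta$. We conclude that $\operatorname{spt}V\cap\mathbf B_r(q)$ lies within $C\delta r$ of $\bigcup_j\pi_j^+$, which is trivial for the points outside $Z$. Each page of the book in (2) therefore has its conormal within $C\delta$ of some $\omega_j$. But $X_0$ is within $\delta^2r=\delta s$ of that book and at distance $s$ from its spine. So $X_0$ is not bad, a contradiction. ∎

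### 2.3. Proof of the main theorems

**Definition 2.6.** A point $p\in\Gamma$ is *collapsed* if $\Theta(p)=Q/2$ for an integer $Q\ge1$ and the following holds for all $q\in\Gamma$ near $p$: $\Theta(q)\ge Q/2$, and in case of equality every tangent cone at $q$ is a multiple of a half-plane.

**Theorem 2.7.** *Collapsed points are regular, with $J=1$.*

Sections 3–6 prove this theorem. We first derive the main results from it.

*Proof of Theorem 1.1.* Openness is clear. We show by induction on $Q$, for all $V$ at once, that every continuity point $p$ with $\Theta(p)=Q/2$ lies in the closure of $\operatorname{Reg_b}(V)$. The case $Q=0$ is Lemma 2.3.

Let $Q\ge1$. The continuity points near $p$ have density $Q/2$ and are dense, so $\Theta\ge Q/2$ near $p$. Conversely, nearby points of density $Q/2$ are then continuity points. If $p$ is collapsed, we apply Theorem 2.7.

Otherwise, there are continuity points $q$ arbitrarily near $p$ with a tangent cone that has at least two pages. By Proposition 2.5, $V=\sum_jV_j$ near $q$, where the $V_j$ are stationary away from $\Gamma$ and lie in disjoint wedges along $\Gamma$. Each $V_j$ has density less than $Q/2$ at $q$, hence near $q$. By induction, each $\operatorname{Reg_b}(V_j)$ is open and dense near $q$. Their intersection consists of regular points of $V$. ∎

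*Proof of Theorem 1.2.* We argue as in [DDHM, Chapter 2]. At a regular boundary point, the cross-section of the tangent cone is a length minimizing sum of rays with boundary $\pm[\![0]\!]$. Any incoming ray must be opposite to any outgoing ray. So there is either one sheet of multiplicity one, or two sheets of different multiplicities.

Let $\Lambda$ be a component of the interior regular set. The multiplicity of $T$ is constant on $\Lambda$. The interior singular set is $\mathcal H^{m-1}$-null [Alm], so $\partial[\![\Lambda]\!]=c[\![\Gamma]\!]$ by [Fe, 4.1.20, 4.1.31]. Minimality excludes $c=0$. Near a regular boundary point, $\Lambda$ contains at most one sheet, so $c=\pm1$. Then $\pm[\![\Lambda]\!]$ is a competitor for $T$, and minimality forces $T=[\![\Lambda]\!]$. In particular there is only one sheet at each regular boundary point. ∎

## 3. Decay at collapsed points

**Theorem 3.1.** *Let $p$ be collapsed. There are $\beta\in(0,\min\{\alpha,\frac12\}]$, a constant $C_p$, and half-planes $\pi_q^+$ bounded by $L_q$ and depending continuously on $q$, such that*
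$$\operatorname{dist}(X,\pi_q^+)\le C_p|X-q|^{1+\beta}$$
*for all $q\in\Gamma$ and $X\in\operatorname{spt}V$ near $p$.*

After rescaling we may add the following to Assumption 2.1.

**Assumption 3.2.** The conditions on $q$ in Definition 2.6 hold for all $q\in\Gamma\cap\mathbf B_3$, and $|\Theta(q,r)-Q/2|\le\frac18$ for these $q$ and all $r\le1$.

Define the flatness by
$$\mathbf f(q,r)=\inf_{\pi^+}\ \sup\{r^{-1}\operatorname{dist}(X,\pi^+):X\in\operatorname{spt}V\cap\overline{\mathbf B}_r(q)\},$$
where $\pi^+$ ranges over the half-planes bounded by $L_q$.

**Proposition 3.3 (Improvement of flatness).** *There is $\varepsilon_0>0$ such that, under Assumption 3.2, the conditions $\mathbf f(0,1)\le\delta\le\varepsilon_0$ and $\varepsilon\le\varepsilon_0\delta^2$ imply $\mathbf f(0,\eta)\le\delta/2$ for some $\eta\in[\varepsilon_0,10^{-1/\alpha}]$.*

*Proof of Theorem 3.1.* At a small scale, $V$ is close to a tangent cone at $p$. Proposition 3.3 then applies with $\delta=\varepsilon_0$ at every $q$ near $p$. Rescaling by $\eta$ divides $\varepsilon$ by at least $10$, so the proposition can be iterated. This gives $\mathbf f(q,r)\le C_pr^\beta$ uniformly in $q$.

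At each scale $V$ is close to $Q$ times the optimal half-plane. Hence the optimal half-planes of two comparable nested balls of radius about $r$ differ by $O(r^\beta)$. Summing over dyadic scales gives the theorem. ∎

### 3.1. Decay on average along the boundary

Integrality enters through the next lemma, which abstracts the argument of [OA1, Lemma 2.5].

**Lemma 3.4.** *Let $O\subset\mathbb R^m$ be bounded, open and connected, and let $O'\Subset O$. Let $\nu\ge0$ be a finite measure on $O$ and $\mathcal N:O\to\{0,1,2,\dots\}$. Suppose that $|\nu-\mathcal N\,dx|(O)\le\delta$ and*
$$\Big|\int\operatorname{div}Y\,d\nu\Big|\le\delta\|DY\|_\infty\qquad\text{for all }Y\in C^1_c(O;\mathbb R^m).$$
*If $\delta$ is small, then $|\nu-Q'dx|(O')\le C\delta$ for some integer $Q'$. The constants depend only on $O$, $O'$ and a bound for $\nu(O)$.*

*Proof.* By a covering argument, it suffices to treat $O=B_2$ and $O'=B_1$. We have $\nabla\nu=\operatorname{div}F$ for a matrix measure $F$ of mass at most $C\delta$. The distribution $\nu-\Delta^{-1}\operatorname{div}\operatorname{div}F$ is harmonic in $B_2$, and its gradient is $O(\delta)$ as a distribution. So it is within $C\delta$ of a constant $c$ on $B_{3/2}$. It follows that $\int\chi\,d(\nu-c\,dx)=O(\delta)$ for a fixed cutoff $\chi$ between $B_1$ and $B_{3/2}$.

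The Calderón–Zygmund weak $(1,1)$ inequality, applied after mollifying, also gives
$$|\{|\mathcal N-c|>t\}\cap B_{3/2}|\le C\delta/t.$$
Taking $t$ a large multiple of $\delta$ shows that $|c-Q'|\le C\delta$ for an integer $Q'$. Taking $t=\frac12$ shows that $\mathcal N=Q'$ outside a set of measure $C\delta$. Thus the negative part of $\nu-Q'dx$ has mass at most $C\delta$ in $B_{3/2}$. Testing with $\chi$ bounds the positive part in $B_1$. ∎

We now average the monotonicity formula over centers in $\Gamma$, in the spirit of [HS, Si2].

**Proposition 3.5.** *There is $\beta_0>0$ with the following property. Under Assumption 3.2, for each $s\le2^{-7}$ there are $q\in\Gamma\cap\mathbf B_{1/4}$ and a half-plane $\pi^+_q$ bounded by $L_q$ such that*
$$\operatorname{dist}(X,\pi_q^+)\le Cs^{1+\beta_0}\big(\mathbf f(0,1)+\varepsilon^{1/2}\big)$$
*for all $X\in\operatorname{spt}V\cap\mathbf B_{s/2}(q)$ with $\operatorname{dist}(X,\Gamma)\ge s/8$.*

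*Proof.* Put $G(q,s)=\hat\Theta(q,s)-Q/2\ge0$. For $q\in\Gamma\cap\mathbf B_1$ and $s\le\frac1{32}$, use coordinates centered at $q$ with $L_q=\{z=0\}$, and define
$$\mathcal P(q,s)=s^{-m}\int_{\mathbf B_{4s}(q)}\Big(\sum_{i<m}|e_i^\perp|^2+s^{-2}|z^\perp|^2\Big)d\mu.$$

*Step 1: $G(q,s)\le C\mathcal P(q,s)+C\varepsilon s^\alpha$.* We may assume that $\mathcal P=\mathcal P(q,s)$ is small. Measure lengths in units of $s$. Fix $\chi\in C_c^\infty(1,2)$ with integral one, and set
$$\tilde\phi(x',t)=\chi(t)\int_0^\infty\phi(|(x',t')|)\,dt',\qquad k(x',t)=\frac1t\int_0^t\big(\phi(|(x',t')|)-\tilde\phi(x',t')\big)dt'.$$
The field $k(x',|z|)z$ is smooth and supported in $\mathbf B_3$. Its tangential divergence is $\phi-\tilde\phi+O(\sum_i|e_i^\perp|^2+|z^\perp|^2)$. By (2.2),
$$\int\phi\,d\mu=\int\tilde\phi\,d\mu+O(\mathcal P+\varepsilon s^\alpha).$$

Let $\nu$ be the image of $\mu$ under $(x',z)\mapsto(x',|z|)$, restricted to $O=\{|x'|<2,\ \frac12<t<3\}$. Let $\Pi$ be the projection onto $L_q\oplus\mathbb Rz$. The integral of $|S-\Pi|^2$ over the preimage of $O$ is at most $C\mathcal P$.

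A field $Y=(Y',Y_m)$ on $O$ lifts to $(Y',Y_mz/|z|)$. The differential of the lift is block diagonal with respect to $\Pi$, so its tangential divergence is $\operatorname{div}Y+O(|S-\Pi|^2\|Y\|_{C^1})$. The tangential Jacobian of $(x',|z|)$ is $1+O(|S-\Pi|^2)$. By the area formula, Lemma 3.4 applies with $\delta=C\mathcal P$.

We obtain $|\Theta(q,s)-Q'/2|\le C\mathcal P+C\varepsilon s^\alpha$ for an integer $Q'$. Assumption 3.2 forces $Q'=Q$.

*Step 2: hole filling.* The map $q'\mapsto(X-q')^\perp$ is affine. Its mean square over $L_q\cap\mathbf B_s(q)$ therefore controls $s^2\sum_i|e_i^\perp|^2+|z^\perp|^2$ for $X\in\mathbf B_{4s}(q)$. Replacing $L_q$ by $\Gamma$ costs $C\varepsilon^2s^{2+2\alpha}$. So Step 1 and (2.3) give
$$G(q,s)\le Cs^{1-m}\int_{\Gamma\cap\mathbf B_{2s}(q)}\big(G(q',32s)-G(q',s)\big)\,dq'.$$

Let $\bar G(s)=\int_{\Gamma\cap\mathbf B_{1/4+s}}G(q,s)\,dq$. Integrating in $q$ yields $\bar G(s)\le C(\bar G(32s)-\bar G(s))$. Hence $\bar G(s)\le Cs^{2\beta_0}\bar G(\frac1{32})$ for some $\beta_0>0$.

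Suppose $\mathbf f(0,1)$ is attained by a half-plane in $\{y=0\}$. Apply (2.2) to a squared cutoff times the field $y$. This is Caccioppoli's inequality: the squared tilt of $V$ from $\{y=0\}$ has integral at most $C(\mathbf f(0,1)^2+\varepsilon)$ over $\mathbf B_{1/2}$. By Step 1, the same bound holds for $\bar G(\frac1{32})$. Consequently, some $q\in\Gamma\cap\mathbf B_{1/4}$ satisfies
$$\int_0^{4s}G(q,t)^{1/2}\,\frac{dt}t\le Cs^{\beta_0}\big(\mathbf f(0,1)+\varepsilon^{1/2}\big).\tag{3.1}$$

*Step 3: conclusion.* By (3.1), $\Theta(q)=Q/2$. So a tangent cone at $q$ is supported in a half-plane $\pi_q^+$. Let $F$ be Lipschitz and supported in $\overline{\mathbf B}_1$. Applying (2.2) to $F((X-q)/t)(X-q)$, after smoothing $F$, and using (2.3), we find
$$\Big|t\partial_t\Big(t^{-m}\int F\big((X-q)/t\big)\,d\mu\Big)\Big|\le C\operatorname{Lip}(F)\,G(q,4t)^{1/2}.$$

Choose $F(X)=\phi(|X|)\operatorname{dist}(X,\pi_q^+-q)$. The differentiated quantity tends to zero along a sequence $t\to0$, so its value at $t=s$ is bounded by (3.1). The function $\operatorname{dist}(\cdot,\pi^+_q)$ is convex, hence subharmonic on $V$ away from $\Gamma$. The mean value inequality on $\mathbf B_{s/8}(X)$ concludes the proof. ∎

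### 3.2. Proof of the improvement of flatness

The argument is modelled on Krylov's boundary gradient estimate [Kr].

*Proof of Proposition 3.3.* Suppose the statement fails for $\varepsilon_0=1/k$, with data $V_k,\delta_k,\varepsilon_k$. We may assume that $\pi^+=\{y=0,\ x_m\ge0\}$ is optimal for each $k$. Then $V_k\to Q|\pi^+|$ in $\mathbf B_1$.

Given $X\in\operatorname{spt}V_k\cap\mathbf B_{1/4}$, apply Lemma 2.4 with $s=0$ in the ball of radius $\frac12$ about the nearest boundary point. This gives
$$\operatorname{dist}(X,\pi^+)\le C\delta_k(x_m)_++C\varepsilon_k.\tag{3.2}$$
Along a subsequence, the sets $\{(x,y/\delta_k):(x,y)\in\operatorname{spt}V_k\cap\mathbf B_{1/4}\}$ converge over $B_{1/5}$ to a closed set $K$. It has nonempty fibers over $B_{1/5}^+=B_{1/5}\cap\{x_m>0\}$, and $|u|\le Cx_m$ for $(x,u)\in K$.

For a unit vector $e\in\mathbb R^n$, let $v^e(x)=\max\{u\cdot e:(x,u)\in K\}$. This upper semicontinuous function is subharmonic in $B^+_{1/5}$. Indeed, suppose $v^e-b$ had a strict local maximum, with $b$ smooth and $\Delta b<0$. For $C_b$ large, the function $y\cdot e/\delta_k-b(x)+C_b|y|^2$ would violate the maximum principle on $V_k$.

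Let $\lambda^e(r)=\sup_{B_r^+}v^e/x_m$, and let $\lambda^e$ be its limit as $r\downarrow0$. Fix small $s$ and $r$. By (3.2), $V_k$ satisfies $\mathbf f(0,r)\le C\delta_k$ for large $k$. Apply Proposition 3.5 at scale $r$ and let $k\to\infty$. We obtain $a\in\mathbb R^n$ and a ball $B^*\subset B^+_{r/2}$ of radius $rs/10$, centered at height $rs/4$, over which $|u-ax_m|\le Cs^{\beta_0}x_m$ on $K$.

The function $\lambda^e(r)x_m-v^e$ is nonnegative and superharmonic in $B_r^+$. On $B^*$ it is at least $(\lambda^e-a\cdot e-Cs^{\beta_0})x_m$. Comparison with the harmonic measure of $B^*$ and Hopf's lemma give
$$\lambda^e(r)-\lambda^e\ge c(s)\big(\lambda^e-a\cdot e-Cs^{\beta_0}\big).$$
Add the inequalities for $e$ and $-e$, then let $r\to0$ and afterwards $s\to0$. We get $\lambda^e+\lambda^{-e}\le0$.

Applying this to the coordinate vectors, we find $\lambda\in\mathbb R^n$ with $|u-\lambda x_m|=o(|x|)$ on $K$. Also, (3.2) gives $x_m\ge-C\varepsilon_k$ on $\operatorname{spt}V_k\cap\mathbf B_{1/4}$. For small fixed $\eta$ and large $k$, the half-plane $\{y=\delta_k\lambda x_m,\ x_m\ge0\}$ then shows that $\mathbf f(0,\eta)\le\delta_k/2$, a contradiction. ∎

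## 4. Normal estimates on a reference graph

This section concerns interior cylinders. Suppose that $V$ is stationary in such a cylinder, has bounded mass ratio, and lies close to a plane. By Allard's compactness theorem, $V$ is close to an integer multiple of that plane in the interior. We call the integer the *multiplicity* of the cylinder. Overlapping cylinders of comparable size have the same multiplicity, so it is preserved along chains of such cylinders.

**Assumption 4.1.** $V$ is stationary in $\mathbf C_1$ with multiplicity $Q$. The manifold $M$ is the graph of a smooth $f:B_1\to\mathbb R^n$, with second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. For small constants $c_0$ and $h_0$,
$$|Df|\le c_0,\quad\|D^2f\|_{C^3}\le\mathbf a\le1,\quad\|H\|_{C^1}\le h^2,\quad|y-f(x)|\le h\le h_0\ \text{ on }\operatorname{spt}V.$$

Let $\mathbf p$ be the nearest point projection onto $M$, let $N=X-\mathbf p(X)$, and let $\Pi$ be the projection onto $T_{\mathbf p(X)}M$. Functions and fields on $M$ are extended by composition with $\mathbf p$. Set
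$$\mathsf B=\Pi-\Pi S\Pi,\qquad\mathsf J=\Pi^\perp S\Pi,\qquad\theta^2=\operatorname{tr}\mathsf B,$$
$$\mathbf e=\mathbf p_\#\mu-Q\,\mathcal H^m\llcorner M,\qquad\mathbf d=\mathbf p_\#(\theta^2\mu).$$
Since $S^2=S$, we have $\mathsf J^T\mathsf J=\mathsf B-\mathsf B^2\le\mathsf B$.

We use the flat case of [OA1, Theorem 3.1], also restated in [OA2, Section 3].

**Theorem 4.2 (Signed excess).** *Let $V$ be a stationary integral varifold in $\mathbf C_4$, supported in $\{|y|\le1/m\}$. Define $\mathbf e$ and $\mathbf d$ with $M=\{y=0\}$. Suppose that $(|\mathbf e|+\mathbf d)(B_4)\le\delta\le\delta_0(m,n,Q)$. If $w$ is supported in $B_1$, $0\le w\le1$ and $\operatorname{Lip}w\le1$, then*
$$\int w\,d(2\mathbf e-\mathbf d)\le\delta\,|\log\delta|^{-5}.$$

The bound in [OA1] is $\delta\exp(-F_Q(|\log\delta|))$ with $F_Q(t)/\log t\to\infty$, which is stronger.

**Remark 4.3.** Suppose $V$ comes from an area minimizing current $T$. For small $\delta$, compactness shows that $T$ is close to a union of parallel discs. These are equally oriented, since two opposite discs at distance at most $2/m$ do not minimize. So $T$ projects with degree $\pm Q$.

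Almgren's approximation theorem [DS1, Theorem 2.4] then gives $c>0$ and a $Q$-valued map $u$ on $B_1$ with $\operatorname{Lip}u\le C\delta^c$ and $\int|Du|^2\le C\delta$. Its graph equals $T$ outside a cylinder in which both have mass at most $C\delta^{1+c}$. On the graph, $2\mathbf e-\mathbf d$ has density $O(|Du|^4)$. Thus $|2\mathbf e-\mathbf d|(B_1)\le C\delta^{1+c}$, which proves Theorem 4.2 in this case.

### 4.1. First variation and signed excess

Closely related curved estimates appear in [OA1]. We need the explicit dependence on $\mathbf a$.

**Proposition 4.4.** *Under Assumption 4.1, the following hold over any fixed smaller concentric ball. The measure $|\mathbf e|+\mathbf d$ has mass at most $Ch^2$. For tangent fields $Y$ and functions $w$ supported there,*
$$\Big|\int\operatorname{div}Y\,d\mathbf e-\int\mathsf B:\nabla Y\,d\mu\Big|\le C(\mathbf a+h)h^2\|Y\|_{C^1},\tag{4.1}$$
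$$\Big|\int\big(2N\cdot\mathsf JY+|N|^2\operatorname{div}Y\big)d\mu\Big|\le C(\mathbf a+h)h^2\|Y\|_{C^1},\tag{4.2}$$
$$\Big|\int\big(w\theta^2-\tfrac12|N|^2\Delta w\big)d\mu\Big|\le C(\mathbf a+h)h^2\|w\|_{C^2}.\tag{4.3}$$
*If $w\ge0$, then also*
$$\int w\,d(2\mathbf e-\mathbf d)\le C\big(\mathbf a+|\log h|^{-5}\big)h^2\|w\|_{C^2}.\tag{4.4}$$

*Proof. Step 1: the identities.* Write $E=\theta^2+|N|^2$, and let $A_N$ be the shape operator. From $D\mathbf p=(I-A_N)^{-1}\Pi$ we get
$$\operatorname{div}_SN=\theta^2-H\cdot N+O(\mathbf a|N|\theta^2+\mathbf a|N|^2),\tag{4.5}$$
$$\operatorname{div}_SY=\operatorname{div}Y-\mathsf B:\nabla Y+A_N:\nabla Y+\mathsf J:A(\cdot,Y)+O(\mathbf aE\|Y\|_{C^1}).\tag{4.6}$$
For a field $\Xi$ of linear maps from the tangent to the normal bundle of $M$,
$$\operatorname{div}_S(\Xi^TN)=N\cdot\operatorname{div}\Xi+\mathsf J:\Xi+O(E\|\Xi\|_{C^1}).\tag{4.7}$$

Testing stationarity with a squared cutoff times $N$ bounds $\mathbf d$. Take $\Xi=A(\cdot,Y)$ in (4.7) and subtract from (4.6). By the Codazzi equation,
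$$\operatorname{div}_S(Y-A_NY)=\operatorname{div}Y-\mathsf B:\nabla Y-N\cdot\nabla_YH+O(\mathbf aE\|Y\|_{C^1}).$$
Since $\int_M\operatorname{div}Y=0$, this proves (4.1).

The tangential Jacobian of $\mathbf p$ is $1+O(E+|H||N|)$. So Lemma 3.4 applies in graph coordinates to $\mathbf p_\#\mu$ divided by the area element, and it bounds $|\mathbf e|$. Testing with $|N|^2Y$ gives (4.2). Testing with $wN$, and using (4.2) with $Y=\nabla w$, gives (4.3).

*Step 2: a stopping radius.* Restrict $\mathbf d$ to a fixed interior neighborhood of $\operatorname{spt}w$. For $a\in M$, let $r_0(a)$ be the largest $r\ge0$ with $\mathbf d(\overline{\mathbf B}_r(a))\ge r^{m+2}$. For a large constant $C_1$, put
$$r(a)=\max\Big\{C_1h,\ \sup_{a'}\big(r_0(a')-\tfrac1{10}|a-a'|\big)\Big\}.$$
This function is $\frac1{10}$-Lipschitz, and $r_0\le r\le Ch^{2/(m+2)}$.

Apply Vitali's lemma to the balls $\overline{\mathbf B}_{r_0(a)}(a)$, obtaining disjoint balls with centers $a'_l$ and radii $s_l$. Then $r\le C_1h+2\sup_ls_l\mathbf 1_{\mathbf B_{Cs_l}(a'_l)}$. Hence
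$$\int_Mr^2\le Ch^2+C\sum_ls_l^{m+2}\le Ch^2.$$
A Whitney partition for $r(\cdot)$ splits $w$ into pieces $w_k\ge0$ supported in $\mathbf B_{r_k}(a_k)$, where $r_k=r(a_k)$ and $\sum_kr_k^{m+2}\le Ch^2$. Normalize $\|w\|_{C^2}=1$, so that $|\nabla^lw_k|\le Cr_k^{-l}$ for $l\le2$.

*Step 3: comparison with the tangent plane.* Fix $k$ and drop it from the notation. Write $M$ as the graph of $g$ over $T_aM$, and let $\theta_0,\mathbf e_0,\mathbf d_0$ refer to this plane. Put $u=y-g(x)$. Over $B_{8r}$,
$$|u|\le Ch,\quad|y|\le r/m,\quad|Dg|+|\theta-\theta_0|\le C\mathbf ar,\quad|\Delta g|\le C(h^2+\mathbf ar^2).$$
This cylinder has multiplicity $Q$, because $C_1$ is large. Since $10r>r_0(a)$, we have $\mathbf d_0(B_{8r})\le Cr^{m+2}$. As in Step 1, Lemma 3.4 gives $|\mathbf e_0|(B_{4r})\le Cr^{m+2}$. Regarding $w$ as a function of $x$, we obtain from Theorem 4.2
$$\int w\,d(2\mathbf e_0-\mathbf d_0)\le Cr^{m+2}|\log h|^{-5}.$$

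The horizontal coordinate of $\mathbf p(X)$ is $x+Dg^Tu+O(\mathbf ar^3)$, and the area element of $M$ is $1+O(\mathbf ar^2)$. Also $\int\theta_0\,d\mu\le Cr^{m+1}$. Therefore
$$\int w\,d(2\mathbf e-\mathbf d)=\int w\,d(2\mathbf e_0-\mathbf d_0)+2\int\nabla w\cdot Dg^Tu\,d\mu+O(\mathbf ar^{m+2}).$$
The horizontal field $w\,Dg^Tu$ has tangential divergence
$$\nabla w\cdot Dg^Tu+w\,\Delta g\cdot u-w|Dg|^2+O(\mathbf ar\theta_0).$$
So $\int\nabla w\cdot Dg^Tu\,d\mu=O((\mathbf a+h)r^{m+2})$. Summing over $k$ proves (4.4). ∎

If $M$ is minimal, (4.5) gives $\Delta_V|N|^2\ge-C|N|^2$. The mean value inequality then yields
$$\sup_{\operatorname{spt}V\cap\mathbf C_{1/2}}|y-f(x)|^2\le C\int_{\mathbf C_{3/4}}|y-f(x)|^2\,d\mu.\tag{4.8}$$

### 4.2. Centered fits

A *fit of height $h$* on $B_r(x_0)$ is a smooth solution $f$ of the minimal surface system with $|Df|\le c_0$ and $|y-f(x)|\le hr$ on $\operatorname{spt}V\cap\mathbf C_r(x_0)$. Fits satisfy interior estimates of all orders. Correcting a fit by a Jacobi field, as we do next, is an idea from [BDF] and [OA1].

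**Lemma 4.5.** *Consider fits of height $h\le h_0$ on balls of radius comparable to $1$, in cylinders of multiplicity $Q$. The following estimates hold in every $C^k$ norm, on fixed compact subsets of the domains.*

1. *Two fits differ by $O(h)$.*
2. *To each fit $f$ one can associate a function $\tilde f=f+O(h)$ on the concentric ball of half the radius, whose graph has mean curvature $O(h^2)$. Any two of these centered fits differ by $O(h^2)$.*

*Proof.* (1) By the bound on $\mathbf e$, two fits differ by at most $Ch$ outside a set of measure $Ch^2$. They are Lipschitz, so their difference is $O(h)$ in $L^1$. It solves a linear elliptic system, and interior estimates apply.

(2) Let $M$ be the graph of a fit on $B_1$, and let $\mathcal L$ be its Jacobi operator. For a normal field $\eta$,
$$\operatorname{div}_S\eta=\mathsf J:\nabla^\perp\eta-A_\eta:A_N+O(E\|\eta\|_{C^1}).$$
Subtract this from (4.7) with $\Xi=\nabla^\perp\eta$. We find that $\mathbf m=Q^{-1}\mathbf p_\#(N\mu)$ satisfies
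$$|\langle\mathbf m,\mathcal L\eta\rangle|\le Ch^2\|\eta\|_{C^2}$$
for $\eta$ supported over $B_{7/8}$.

Since $c_0$ is small, the Dirichlet problem for $\mathcal L$ over $B_{7/8}$ is invertible. Let $\chi$ be a cutoff between $B_{3/4}$ and $B_{7/8}$. Define the distribution $v$ by $\langle v,\eta\rangle=\langle\mathbf m,\mathcal L(\chi\mathcal L^{-1}\eta)\rangle$. By Schauder estimates, $|\langle v,\eta\rangle|\le Ch^2\|\eta\|_{C^1}$.

Then $\xi=\mathbf m-v$ is a Jacobi field over $B_{3/4}$, hence smooth and $O(h)$. Its normal graph has mean curvature $O(h^2)$, and we write it as the graph of $\tilde f$. On $\operatorname{spt}V$,
$$y-\tilde f(x)=\Lambda(N-\xi)+O(h^2),\qquad\text{where }\Lambda(v',v'')=v''-Df\,v'.$$
The bounds on $v$ and $\mathbf e$ now give
$$\Big|\int\eta(x)\cdot(y-\tilde f(x))\,d\mu\Big|\le Ch^2\|\eta\|_{C^1}\qquad\text{for }\eta\in C_c^1(B_{1/2};\mathbb R^n).$$

Let $u$ be the difference of two centered fits. By (1), $u=O(h)$. By the last estimate, $\int\eta\cdot u\,d\mu=O(h^2\|\eta\|_{C^1})$. Replacing $\mu$ by $Q\,\mathcal H^m\llcorner M$ costs the same amount, so $u$ is $O(h^2)$ in the dual of $C^1_c$. It solves a linear elliptic system with right side $O(h^2)$, and interior estimates conclude the proof. ∎

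## 5. Existence of the external center manifold

Let $0$ be collapsed, with $\pi_0^+=\{y=0,\ x_m\ge0\}$. Let $\Omega\subset\mathbb R^m$ be the domain above the projection of $\Gamma$. From now on, $\rho$ denotes the regularized distance from $\partial\Omega$ in $\Omega$. By (2.1), $|\nabla\rho-e_m|\le C\varepsilon$ and $|D^k\rho|\le C_k\varepsilon\rho^{1+\alpha-k}$ for $k\ge2$.

By Theorem 3.1, the following holds for any prescribed $\varepsilon$, after rescaling and restricting $V$ to $\{|y|<1\}$.

**Assumption 5.1.** In $\mathbf C_2$, the set $\operatorname{spt}V\setminus\Gamma$ lies over $\Omega$. For $x\in\Omega\cap B_1$, the cylinder $\mathbf C_{\rho(x)/2}(x)$ has multiplicity $Q$ and admits an affine fit of slope at most $\varepsilon$ and height $\varepsilon\rho(x)^\beta$.

Let $h(x,r)$ be the least height of a fit on $B_r(x)$; it is attained by compactness. Define
$$\kappa=\rho^{\beta-1},\qquad\psi=\rho-\frac{\rho^{1+\beta}}{\beta(1+\beta)}+|x'|^2,\qquad\ell_\tau=\min\Big\{\frac1\tau,\frac\rho{100}\Big\}.$$

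**Assumption 5.2 (Hierarchy of the parameters).** We choose $t_0$ small, then $\tau_0$ large, and then $\varepsilon$ small. The parameter $\tau$ ranges over $\{2^k\tau_0:k\ge0\}$. We write $o(1)$ for quantities that these choices make as small as we wish, uniformly in $\tau$. Constants $C$ do not depend on $t_0,\tau_0,\varepsilon,\tau$.

For $t\le t_0$, put $\Omega_t=\{x\in\Omega:\rho<2t_0,\ \psi<t\}$. On this set $\rho^\beta$, $|x'|$ and $\kappa^{-1}$ are $o(1)$. Define $t(\tau_0)=t_0$ and $t(2\tau)=t(\tau)-\tau^{-1/2}$, so that $t(\tau)\ge t_0/2$. We will prove by induction on $\tau$ that
$$h(x,\ell_\tau(x))\le\exp(-\tau^{1/4})\qquad\text{for all }x\in\Omega_{t(\tau)}.\tag{$\mathrm I_\tau$}$$
For $\tau=\tau_0$ this follows from Assumption 5.1.

Fix $\tau$ and assume $(\mathrm I_{\tau'})$ for all $\tau'\le\tau$. Write $t=t(\tau)$ and $\ell=\ell_\tau$. Take a Whitney partition of unity $\{\vartheta_i\}$ at scale $\ell$, with $\vartheta_i$ supported in $B_{\ell_i/20}(x_i)$. A subscript $i$ on $\ell$, $\kappa$ or $\psi$ means evaluation at $x_i$. Put
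$$h_i=h(x_i,\ell_i),\qquad h_i^*=\max\{h_j:|x_j-x_i|\le10\ell_i\},\qquad I=\{i:x_i\in\Omega_{t-100/\tau}\}.$$

For $x_i\in\Omega_t$, let $\tilde f_i$ be the centered fit obtained from an optimal fit on $B_{\ell_i}(x_i)$. The *external center manifold* $\mathcal M^*$ is the graph over $\Omega_{t-1/\tau}$ of
$$g^*=\sum_i\vartheta_i\tilde f_i.$$
The objects $N,\mathsf B,\mathsf J,\theta,\mathbf e$ now refer to $\mathcal M^*$.

**Theorem 5.3 (External center manifold).** *For every $i\in I$, we have $h_i^*=o(1)\kappa_i\ell_i$, and:*

1. *after rescaling $B_{5\ell_i}(x_i)$ to unit size, $\mathcal M^*$ satisfies Assumption 4.1 with $h=Ch_i^*$, $\mathbf a=o(1)\kappa_i\ell_i$ and slope $o(1)$;*
2. *$\displaystyle h(x_i,2\ell_i)^2\le C\ell_i^{-m-2}\int_{\mathbf C_{3\ell_i}(x_i)}|N|^2\,d\mu+C(h_i^*)^4\le C(h_i^*)^2.$*

*Proof.* If $\ell_j=\rho(x_j)/100$, then $h_j\le C\varepsilon\rho(x_j)^\beta$. Otherwise $\ell_j=1/\tau$ and $h_j\le\exp(-\tau^{1/4})$. In both cases $h_j=o(1)\kappa_j\ell_j$.

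Fix $x\in\Omega_t$, and consider the optimal fits on $B_{\ell_{\tau'}(x)}(x)$ for $\tau_0\le\tau'\le\tau$. Their heights are small, so all these cylinders have multiplicity $Q$. By Lemma 4.5(1), compare the first fit with the affine fit of Assumption 5.1, and each later fit with its predecessor. The radius changes only when it equals $1/\tau'$. Hence the last fit $f$ satisfies, on $B_{3\ell(x)/4}(x)$,
$$|D^2f|\le C\varepsilon\tau_0^2\,\kappa(x)+C\sum_{\tau'\ge\tau_0}\tau'\exp(-\tau'^{1/4})=o(1)\kappa(x).$$
In the same way $|Df|=o(1)$. Interior estimates give $|D^kf|=o(1)\kappa\ell^{2-k}$ on $B_{\ell(x)/2}(x)$ for $2\le k\le5$.

On $B_{\ell_j/4}(x_j)$ we have $g^*-\tilde f_j=\sum_l\vartheta_l(\tilde f_l-\tilde f_j)$. By Lemma 4.5(2), this difference is quadratic in the heights of the fits involved, in each rescaled $C^k$ norm. This proves (1).

By (1) and the implicit function theorem, the minimal surface system on $B_{4\ell_i}(x_i)$ has a solution with boundary values $g^*$ that differs from $g^*$ by $O((h_i^*)^2)$ in the rescaled $C^2$ norm. Applying (4.8) to this solution proves (2). ∎

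## 6. Carleman estimate and unique continuation

We keep the setting of Section 5. Regard $\rho$ and $\psi$ as functions on $\mathcal M^*$, and take all derivatives in its induced metric. Let $W=e^{-2\tau\psi}$, $W_i=W(x_i)$, and $\omega_i=\tau\kappa_iW_i\ell_i^m$. Since $\tau\ell\le1$, these weights are comparable on neighboring balls.

**Theorem 6.1 (Carleman estimate).** *We have $\sum_{i\in I}\omega_ih_i^2\le C\tau^2e^{-2\tau t}$.*

*Proof of Theorem 2.7.* Let $x\in\Omega_{t(2\tau)}$, and choose $i$ with $x\in\operatorname{spt}\vartheta_i$. The indices $j$ that enter $h_i^*$ belong to $I$ and satisfy $\psi_j\le t-\frac12\tau^{-1/2}$. Theorems 5.3(2) and 6.1 give
$$h(x,\ell_{2\tau}(x))^2\le C(h_i^*)^2\le C\tau\ell_i^{-m}\exp(-\tau^{1/2}).$$
If $\ell_i\ge\exp(-\tau^{1/3})$, this proves $(\mathrm I_{2\tau})$ at $x$. Otherwise $\rho(x)\le C\exp(-\tau^{1/3})$, and $(\mathrm I_{2\tau})$ at $x$ follows from Assumption 5.1. The induction is complete.

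For $x\in\Omega_{t_0/2}$ and every $r\le\rho(x)/100$, the cylinder $\mathbf C_r(x)$ therefore has multiplicity $Q$ and a fit of height $o(1)$. So $\operatorname{spt}V$ is a single graph over $\Omega_{t_0/2}$, of a function $f$ with small local Lipschitz constant. Its multiplicity is $Q$ almost everywhere.

Allard's theorem, applied to $Q^{-1}V$, shows that $f$ is smooth. Comparison with the affine fits gives $|D^2f|\le C\rho^{\beta-1}$. Hence $f$ is $C^{1,\beta}$ up to $\partial\Omega$ near $0$, and its graph has boundary $\Gamma$. ∎

*Proof of Theorem 6.1. Step 1: a pointwise inequality.* Primes denote derivatives with respect to $\rho$. By Theorem 5.3(1) and the bounds on $\rho$, we have $|\nabla\rho|=1+o(1)$, $\nabla\psi=\nabla\rho+o(1)$, $\nabla^2\rho=o(1)\kappa$, and
$$\nabla^{2+k}\psi=-\kappa^{(k)}\,d\rho^{\otimes(2+k)}+o(1)\kappa\ell^{-k},\qquad k=0,1,2.\tag{6.1}$$
In particular,
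$$\nabla^2W=W\big(4\tau^2\,d\psi\otimes d\psi+2\tau\kappa\,d\rho\otimes d\rho+o(1)\tau\kappa\big),\qquad\Delta W>0.$$

Put $\varpi=|\nabla\psi|^2$ and $\lambda=\tau+1/\rho$, and define
$$Z=W\big(4\tau^3\varpi\nabla\psi+2\tau\kappa\lambda\nabla\rho\big),\qquad F=W\big(4\tau^4\varpi^2+2\tau\kappa\lambda^2\big).$$
We use $\mathsf B\ge\mathsf J^T\mathsf J$ and expand the squares $|\mathsf J\nabla\psi-\tau\varpi N|^2\ge0$ and $|\mathsf J\nabla\rho-\lambda N|^2\ge0$. This gives
$$\mathsf B:\nabla^2W\ge2N\cdot\mathsf JZ-F|N|^2-o(1)\tau\kappa W\theta^2.\tag{6.2}$$

Let $\equiv$ denote equality up to $o(1)\tau\kappa\ell^{-2}$. From (6.1), $\tau\ell\le1$ and $\kappa\ell=o(1)$, we compute
$$-W^{-1}\operatorname{div}Z\equiv8\tau^4\varpi^2-4\tau^3\operatorname{div}(\varpi\nabla\psi)+4\tau^2\kappa\lambda-2\tau(\kappa\lambda)',$$
$$\tfrac14W^{-1}\Delta^2W\equiv4\tau^4\varpi^2-4\tau^3\operatorname{div}(\varpi\nabla\psi)-4\tau^2\kappa'+\tfrac12\tau\kappa''.$$
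Set $\Phi=-\operatorname{div}Z-F-\frac14\Delta^2W$. The terms containing $\varpi$ cancel exactly, leaving
$$W^{-1}\Phi\equiv\tau\kappa\Big(2\tau^2-2(1-\beta)\frac\tau\rho+(1-\beta)\Big(1+\frac\beta2\Big)\frac1{\rho^2}\Big).$$
The bracket is at least $\frac{1-\beta}3(\tau^2+\rho^{-2})$. Therefore
$$\Phi\ge c\,\tau\kappa\ell^{-2}W.\tag{6.3}$$

*Step 2: the local errors.* For each $i\in I$, apply Proposition 4.4 on $B_{5\ell_i}(x_i)$ as follows:

- (4.1) with $Y=\vartheta_i\nabla W$;
- (4.2) with $Y=\vartheta_iZ$;
- (4.3) and (4.4) with $w=\vartheta_i\Delta W\ge0$.

Measure $C^k$ norms at scale $\ell_i$. Then $\|\Delta W\|_{C^2}\le C(\tau^2+\tau\kappa_i)W_i$, and
$$\ell_i^{-1}\|\nabla W\|_{C^1}+\ell_i\|Z\|_{C^1}+\|\Delta W\|_{C^2}\le C\tau W_i/\ell_i.$$
By $(\mathrm I_\tau)$, $|\log(Ch_i^*)|^{-5}\le C\tau^{-5/4}$. By Theorem 5.3, the total error on this ball is thus at most
$$C\Big(o(1)\kappa_i\ell_i\cdot\frac\tau{\ell_i}+\tau^{-5/4}(\tau^2+\tau\kappa_i)\Big)W_i\ell_i^m(h_i^*)^2=o(1)\,\omega_i(h_i^*)^2.$$
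The last term of (6.2) contributes an error of the same size.

*Step 3: summation.* The integrals in Step 2, taken with absolute values inside, are bounded by $C\tau W_i\ell_i^{m-1}(h_i^*)^2$. Assumption 5.1 gives
$$\sum_{x_i\in\Omega_t}\ell_i^{m-1}h_i^2\le C\int_{\Omega\cap B_1}(\tau+\rho^{2\beta-1})\,dx\le C\tau.$$
So the sums over $i\in I$ converge absolutely, and no term arises from $\Gamma$. This is where the tangency of the sheets along $\Gamma$ is used.

Let $\chi=\sum_{i\in I}\vartheta_i$. The derivatives of $\chi$ are supported where $\psi\ge t-C/\tau$. By the last display, all terms coming from that layer add up to at most $CR$, where $R=\tau^2e^{-2\tau t}$.

Write $\Sigma=\sum_{i\in I}\omega_ih_i^2<\infty$, and note that $\sum_{i\in I}\omega_i(h_i^*)^2\le C\Sigma+CR$. Up to errors $o(1)\Sigma+CR$, the summed estimates (4.1), (4.4) and (4.3) give, in this order,
$$\int\chi\,\mathsf B:\nabla^2W\,d\mu=\int\chi\,\Delta W\,d\mathbf e\le\frac12\int\chi\,\Delta W\,\theta^2\,d\mu=\frac14\int\chi\,\Delta^2W\,|N|^2\,d\mu.$$
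Up to the same errors, (6.2) and (4.2) bound the left side from below by $-\int\chi(\operatorname{div}Z+F)|N|^2d\mu$. With (6.3), we obtain
$$\int\chi\,\tau\kappa\ell^{-2}W|N|^2\,d\mu\le o(1)\Sigma+CR.$$

Finally, $h_i\le2h(x_i,2\ell_i)$, and $\chi=1$ on $B_{4\ell_i}(x_i)$ unless $x_i$ lies in the layer. Theorem 5.3(2) therefore gives
$$\Sigma\le C\int\chi\,\tau\kappa\ell^{-2}W|N|^2\,d\mu+C\sum_{i\in I}\omega_i(h_i^*)^4+CR\le o(1)\Sigma+CR.$$
Hence $\Sigma\le CR$. ∎
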